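\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\uH}{\overline{H}}
\newcommand{\lH}{\underline{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator*{\esssup}{ess\,sup}
\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}%
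{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\avint{\Xint-}

\title[A Wiener criterion for degenerate parabolic equations]{A Wiener criterion for degenerate doubly nonlinear parabolic equations in measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wiener criterion, boundary regularity, degenerate PDE, parabolic capacity, intrinsic scaling}
\subjclass[2020]{Primary 35K65. Secondary 35K92, 35B65, 31C45}

\begin{document}

\begin{abstract}
We characterize the regular boundary points of an arbitrary bounded open set in space-time for $\partial_t(u^q)=\Delta_pu$, $p>2$, with positive boundary data, by the divergence of a series of capacities. The case $q=1$ is a Wiener criterion for the degenerate evolutionary $p$-Laplace equation. The criterion holds for measurable coefficients and for any doubling measure supporting a Poincar\'e inequality. In contrast with the case $p=2$, the regular points do not depend on the coefficients. For data that may vanish and $1-1/p<q<1$, regularity is characterized by one further condition.
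\end{abstract}

\maketitle

\section{Introduction}

We determine at which boundary points of a bounded open set $\Omega\subset\R^n\times\R$ the solutions of
\begin{equation}\label{model}
\frac{\partial(u^q)}{\partial t}-\dv(|\nabla u|^{p-2}\nabla u)=0,\qquad p>2,\quad q>0,
\end{equation}
take their boundary values continuously. The diffusion degenerates where $\nabla u=0$, and for $q<1$ the time derivative is singular where $u=0$. When $q=1$, \eqref{model} is the evolutionary $p$-Laplace equation. To the best of our knowledge, the question has been open even for that equation and the Lebesgue measure.

Continuity in the interior is well understood. Henriques and Laleoglu \cite{HL} proved that bounded nonnegative solutions with $0<q<1$ are H\"older continuous whenever the underlying measure is doubling and supports a Poincar\'e inequality, and we keep their setting. Later work covers signed solutions and other exponents \cite{BDLS,Skr}, as well as Harnack inequalities in measure spaces \cite{Ele}.

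At the boundary the model is Wiener's test for the Laplacian. It extends to linear elliptic equations with measurable coefficients \cite{LSW}, and to the $p$-Laplacian, for which sufficiency is due to Maz'ya \cite{Maz} and necessity in full generality to Kilpel\"ainen and Mal\'y \cite{KM}. Evans and Gariepy \cite{EG} proved the criterion for the heat equation, and \cite{GZ} gives a sufficient condition for quasilinear equations with $p=2$. By the work of Petrovski\u{\i} \cite{Pet}, the equations $u_t=\Delta u$ and $u_t=2\Delta u$ have different regular points.

For $p>2$ and $q=1$, Kilpel\"ainen and Lindqvist \cite{KL} developed Perron's method and showed that the elliptic test decides regularity on the lateral boundary of a cylinder; see \cite{GL} for an estimate in cylinders with measurable coefficients. In general domains, regularity has been characterized by the existence of a family of barriers \cite{BBGP}, and it has been decided for special shapes, notably in Petrovski\u{\i}'s problem \cite{BBG}. A barrier theory for the porous medium equation with positive data is in \cite{BBGS}. Suitable capacities are also available \cite{DPP,KKKP,AKP}. What has been missing is a capacitary condition that is both necessary and sufficient. Theorem~\ref{T1} provides one, and Theorem~\ref{T2} describes the effect of the singularity at $u=0$.

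The difficulty is a time lag. A mass $\delta\mu(B_r)$ released in a ball $B_r$ needs a time of order $\delta^{2-p}r^p$ to raise the solution by about $\delta$ throughout the ball. A lower bound at a boundary point can therefore use only the part of the complement that lies this far in the past. Upper bounds by parabolic potentials, such as those in \cite{LSS}, use cylinders that reach the point, so they also count mass that has had no time to arrive. The difference is real. The complement of $\{|x|^p<-t\}$ fills a fixed portion of every cylinder $B_r\times(-r^p,0)$, and yet the origin is irregular \cite{BBG}.

We prove an upper bound with the same lag as the lower bound. The iteration runs over time scales rather than over nested cylinders. It keeps track of the averages of the solution on all balls larger than the current one, and allows them the growth $r^{p/(p-2)}$ known from the Cauchy problem \cite{BCP,DH}. As the remaining time decreases, larger averages become harmless, so the bounds on the large balls reproduce themselves. The bounds on the next few smaller balls are obtained by raising a level, as in \cite{KM}. The lower bound is a weak Harnack estimate in the spirit of \cite{DGV,Kuu08}. Neither half uses a comparison principle, which is a delicate matter for doubly nonlinear equations \cite{AP}.

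Section~\ref{S2} contains the definitions and the two theorems. Section~\ref{S3} collects the estimates for supersolutions, with proofs, since we need them for general measures and time nonlinearities. Section~\ref{S4} proves the theorems and ends with three examples.

\section{Background material and main results}\label{S2}

Throughout, $p>2$, $p'=p/(p-1)$ and $B_r=B(0,r)$. We fix a nontrivial doubling Borel measure $\mu$ on $\R^n$ that supports a weak $(1,p)$-Poincar\'e inequality, and put $d\nu=d\mu\,dt$. The spaces $H^{1,p}$ and $H^{1,p}_0$ are taken with respect to $\mu$, as in \cite{HKM}. By \cite{HK}, there is $\gamma\in(0,1)$ such that, on every ball $B$ of radius $r$,
\begin{equation}\label{sob}
\Big(\avint_B|\psi-\psi_B|^{\frac p{1-\gamma}}\,d\mu\Big)^{1-\gamma}\le Cr^p\avint_B|\nabla\psi|^p\,d\mu .
\end{equation}
The mean $\psi_B$ may be omitted if $\psi\in H_0^{1,p}(B)$, or if $\psi$ vanishes on half of $B$. The embedding $H^{1,p}_0(B)\subset L^p(B)$ is compact.

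We treat the equation
\begin{equation}\label{eq}
\partial_t(u^q)-\dv\cA(x,t,\nabla u)=0,
\end{equation}
where $\cA$ is a Carath\'eodory function on $\R^{n+1}\times\R^n$ and, for some $\cA_0,\cA_1>0$,
\begin{gather*}
\cA(x,t,\xi)\cdot\xi\ge\cA_0|\xi|^p,\qquad |\cA(x,t,\xi)|\le\cA_1|\xi|^{p-1},\\
(\cA(x,t,\xi)-\cA(x,t,\xi'))\cdot(\xi-\xi')\ge0 .
\end{gather*}
An expression $\partial_tw-\dv\bF$ always denotes the functional
\[
\eta\mapsto\int(-w\,\partial_t\eta+\bF\cdot\nabla\eta)\,d\nu,\qquad\eta\in C_0^\infty .
\]
The \emph{data} are $n,p,q,\cA_0,\cA_1$ and the doubling and Poincar\'e constants.

Let $\eta\in L^p(\R;H^{1,p})$ be bounded with compact support. Averaging in space with a fine smooth partition of unity and mollifying in time, we obtain smooth functions with the same bounds that converge to $\eta$ in $L^1$ and weakly in $L^p(\R;H^{1,p})$. If $\partial_t\eta$ is bounded, their time derivatives converge in $L^1$ too, and we call $\eta$ a \emph{test function}. The weak inequalities below thus extend to nonnegative test functions.

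\begin{definition}
A \emph{supersolution} of \eqref{eq} in an open set $G\subset\R^{n+1}$ is a bounded function $u\ge0$ that belongs to $L^p(I;H^{1,p}(B))$ for every cylinder $B\times I\Subset G$, and for which the left side of \eqref{eq} is a nonnegative functional. For a \emph{subsolution} it is nonpositive, and for a \emph{solution} it vanishes.
\end{definition}

Let $\Omega\subset\R^{n+1}$ be bounded and open, and let $0\le g\in C(\partial\Omega)$. For a function $u$ in $\Omega$ and $z\in\overline\Omega$, let $u_*(z)$ and $u^*(z)$ be the essential lower and upper limits of $u$ at $z$. The Perron solutions are
\begin{align*}
\uH g&=\inf\{u_*:\ u\text{ is a supersolution in }\Omega,\ u_*\ge g\text{ on }\partial\Omega\},\\
\lH g&=\sup\{u^*:\ u\text{ is a subsolution in }\Omega,\ u^*\le g\text{ on }\partial\Omega\}.
\end{align*}
We call these two families of functions $u$ the upper and the lower class of $g$.

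\begin{definition}
A point $z_0\in\partial\Omega$ is \emph{regular} if
\begin{equation}\label{reg}
\lim_{\Omega\ni z\to z_0}\uH g(z)=\lim_{\Omega\ni z\to z_0}\lH g(z)=g(z_0)
\end{equation}
for every positive $g\in C(\partial\Omega)$. It is \emph{regular for nonnegative data} if \eqref{reg} holds for every nonnegative $g\in C(\partial\Omega)$.
\end{definition}

For $q=1$ constants can be added to solutions, so the sign of $g$ plays no role. For the evolutionary $p$-Laplace equation and the Lebesgue measure this is the usual notion of \cite{KL,BBGP}, because the bounded $p$-superparabolic functions are exactly the functions $u_*$ with $u$ a bounded weak supersolution \cite{KiL,Kuu09}.

Our capacity is modelled on those of \cite{DPP,AKP}. It involves only $p$ and $\mu$.

\begin{definition}
For a compact subset $K$ of an open cylinder $Q$, let
\[
\capa(K,Q)=\inf\Big\{\int_Q\big(|\nabla\vp|^p+|\bF|^{p'}\big)\,d\nu+|\lambda|(Q)\Big\}.
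\]
The infimum is over all test functions $0\le\vp\le1$ supported in $Q$ and equal to $1$ near $K$, and all decompositions $\partial_t\vp-\dv\bF=\lambda$ in $Q$ with $\lambda$ a finite signed measure.
\end{definition}

Clearly $\capa$ is monotone in $K$, and it is continuous along decreasing sequences of compact sets.

Translate so that $z_0=(0,0)$, and put $\tau_j=2^{-j}$. For $0<r\le\tau_j^{1/p}$ and $0<m\le1$ define
\begin{gather*}
E_j(r)=\big(\overline B_r\times[-2\tau_j,-\tau_j]\big)\setminus\Omega,\\
\cC_j(r)=\frac{\capa\big(E_j(r),B_{2r}\times(-3\tau_j,0)\big)}{\mu(B_r)},\qquad
d_{m,j}(r)=\Big(\frac{r^p}{\tau_j}\Big)^{\frac1{p-1-m}} .
\end{gather*}
Thus $d_{1,j}(r)$ is the oscillation for which a cylinder of radius $r$ and height $\tau_j$ is intrinsic. The terms of the Wiener series are
\begin{equation}\label{delta}
\delta_j(\Lambda)=\sup\big\{d_{1,j}(r):\ 0<r\le\tau_j^{1/p},\ \ \cC_j(r)>\Lambda\,d_{1,j}(r)\big\},
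\end{equation}
with $\sup\emptyset=0$.

\begin{theorem}\label{T1}
Let $p>2$ and $q>0$, and let $\Omega\subset\R^{n+1}$ be any bounded open set. The point $z_0\in\partial\Omega$ is regular for \eqref{eq} if and only if
\begin{equation}\tag{W}\label{W}
\sum_{j=0}^\infty\delta_j(\Lambda)=\infty\qquad\text{for every }\Lambda>0 .
\end{equation}
In particular, the regular points depend neither on $\cA$ nor on $q$.
\end{theorem}

If $q<1$ and the data may vanish, the solution must first become positive near $z_0$. This happens on a slower time scale.

\begin{theorem}\label{T2}
Let $p>2$ and $0<q<1$. The point $z_0$ is regular for nonnegative data if \eqref{W} holds and
\begin{equation}\tag{R}\label{R}
\limsup_{j\to\infty}\ \sup_{0<r\le\tau_j^{1/p}}\frac{\cC_j(r)}{d_{q,j}(r)^q}=\infty .
\end{equation}
If $q>1-1/p$, these two conditions are also necessary.
\end{theorem}

Condition \eqref{R} does not follow from \eqref{W}; see Example~\ref{ex3}. We do not know whether it is necessary when $q\le1-1/p$.

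\begin{remark}
Let $z_0$ lie on the lateral boundary of a cylinder with base $D$. The test functions $\psi(x)^p\chi(t)$ show that, for large $j$, $\cC_j(r)$ is comparable to $d_{1,j}(r)^{2-p}e(r)^{p-1}$, where
\[
e(r)=\Big(\frac{r^p\capa_p(\overline B_r\setminus D,B_{2r})}{\mu(B_r)}\Big)^{\frac1{p-1}}
\]
is the integrand of the elliptic Wiener integral $\int_0e(r)\,dr/r$. The inequality in \eqref{delta} then says, up to constants, that $d_{1,j}(r)<\Lambda^{-1/(p-1)}e(r)$. In general domains a single value of $\Lambda$ does not suffice, as the set $\{|x|^p<-\eps t\}$ with small $\eps$ shows; see Example~\ref{ex1}.
\end{remark}

\section{Absorbing the double nonlinearity and deriving the basic estimates}\label{S3}

One class of functions covers the behaviour of \eqref{eq} both near zero and away from it. Let $0<m\le1$ and $\Gamma\ge1$. A bounded function $v$, locally in $L^p(H^{1,p})$, belongs to $\cS_m$ if
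\[
\sigma:=\partial_t\beta(v)-\dv\bA\ge0
\]
for some $\bA$ and $\beta$ with the following properties. The field $\bA$ satisfies $\bA\cdot\nabla v\ge\cA_0|\nabla v|^p$ and $|\bA|\le\cA_1|\nabla v|^{p-1}$. The function $\beta\in C(\R)\cap C^1(0,\infty)$ is increasing, and
\[
\beta(0)=0,\qquad\Gamma^{-1}s^{m-1}\le\beta'(s)\le\Gamma s^{m-1}\quad\text{for }s>0 .
\]
The functional $\sigma$ is a Radon measure. In statements about $\cS_m$, constants may depend on $m$ and $\Gamma$ as well as on the data.

If $q\le1$, a supersolution $u$ belongs to $\cS_q$. If $q>0$ and $u$ takes values in $[a_0,b_0]\subset(0,\infty)$, then $u-a\in\cS_1$ for every $a\in[a_0,b_0]$, with $\Gamma=\Gamma(q,a_0,b_0)$; here $\beta$ is extended affinely outside the relevant range. For a subsolution the same is true of $a-u$. The class $\cS_m$ is invariant under
\begin{equation}\label{scale}
v\mapsto k^{-1}v(x_0+rx,\,t_0+k^{m+1-p}r^pt).
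\end{equation}
The measure is rescaled and normalized at the same time, which does not change the data.

Whenever we evaluate $v$ at a time, that time is understood to be a Lebesgue point of $t\mapsto v(\cdot,t)\in L^1_{\rm loc}$. Weak inequalities can be integrated between such times.

The following chain rule goes back to \cite{AL}.

\begin{lemma}\label{chain}
Let $\beta$ be continuous and increasing, let $v$ be bounded and locally in $L^p(H^{1,p})$, let $\bA\in L^{p'}_{\rm loc}$, and suppose that $\sigma=\partial_t\beta(v)-\dv\bA\ge0$. Let $f\ge0$ be continuous, nonincreasing, and Lipschitz on the range of $v$, and put $F(s)=\int_0^sf\,d\beta$. Then
\begin{equation}\label{sf}
\sigma_f:=\partial_tF(v)-\dv(f(v)\bA)\ \ge\ |f'(v)|\,(\bA\cdot\nabla v)\,\nu ,
\end{equation}
with equality if $\sigma=0$.
\end{lemma}

\begin{proof}
Let $0\le\zeta\in C_0^\infty$ and test with $h^{-1}\int_t^{t+h}f(v)\zeta\,ds$, where $h>0$. Since $f(s)(\beta(s)-\beta(s'))\le F(s)-F(s')$, the time term is
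\[
\int\frac{\beta(v(t))-\beta(v(t-h))}h\,f(v(t))\,\zeta\,d\nu\le\int\frac{F(v(t))-F(v(t-h))}h\,\zeta\,d\nu .
\]
Letting $h\to0$ gives \eqref{sf}. If $\sigma=0$, taking $h<0$ gives the opposite inequality.
\end{proof}

We record three consequences, all of which have counterparts for subsolutions. First, $f(s)=(k-s)_+$ and Young's inequality give the energy estimate
\begin{multline}\label{energy}
\int G_k(v)\zeta^p\,d\mu\Big|_{t_1}^{t_2}+c\int_{t_1}^{t_2}\!\!\int|\nabla(k-v)_+|^p\zeta^p\,d\nu\\
\le C\int_{t_1}^{t_2}\!\!\int\big((k-v)_+^p|\nabla\zeta|^p+G_k(v)|\partial_t\zeta^p|\big)\,d\nu,
\end{multline}
where $G_k(s)=\int_s^\infty(k-\xi)_+\,d\beta(\xi)$. Second, letting $f$ tend to the indicator of $\{s<b\}$ shows that $\min\{u,b\}$ is a supersolution if $u$ is. Third, every $u$ in the upper class of $g$ satisfies $u\ge\min g$. Indeed, for $k<\min g$ the function $G_k(u)$ has compact support in $\Omega$, and testing \eqref{sf} with $e^{-t}$ shows that it vanishes.

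The next two lemmas supply members of the Perron classes. Only they use the monotonicity of $\cA$.

\begin{lemma}\label{stab}
Let $u_i$ be uniformly bounded supersolutions in $G$. Suppose that almost every point of $G$ has a neighbourhood in which either all $u_i$ are solutions or $\nabla u_i\to0$ in $L^p$. Then a subsequence converges a.e.\ to a supersolution. The same holds for subsolutions.
\end{lemma}

\begin{proof}
By \eqref{energy}, the gradients are locally bounded in $L^p$. For $0\le\psi\in C_0^\infty$, the bounded function $t\mapsto\int u_i^q\psi\,d\mu$ is the sum of a monotone function and a function bounded in $W^{1,p'}$. These functions are therefore precompact in $L^1_{\rm loc}$. By \eqref{sob} and the uniform continuity of $s^q$ on bounded sets, $u_i^q$ is uniformly close in $L^1_{\rm loc}$ to its spatial averages on a small scale. Hence, along a subsequence, $u_i\to u$ a.e., $\nabla u_i\rightharpoonup\nabla u$ and $\bA_i:=\cA(x,t,\nabla u_i)\rightharpoonup\bA$.

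It remains to show that $\bA=\cA(x,t,\nabla u)$. This is clear where $\nabla u_i\to0$. Where the $u_i$ are solutions, we apply the equality in \eqref{sf}, with $f$ affine, to $(u_i,\bA_i)$ and to $(u,\bA)$. It gives $\int\zeta\bA_i\cdot\nabla u_i\,d\nu\to\int\zeta\bA\cdot\nabla u\,d\nu$, and Minty's monotonicity argument identifies $\bA$.
\end{proof}

\begin{lemma}\label{cond}
Let $0\le a<b$. Let $U_a$ and $U_b$ be open subsets of a bounded cylinder $Q=B\times I$, with disjoint closures and $\nu$-null boundaries. There is a function $a\le u\le b$, equal to $a$ in $U_a$ and to $b$ in $U_b$, which is a supersolution in $Q\setminus\overline U_a$ and a subsolution in $Q\setminus\overline U_b$. If $U_a=\emptyset$ and $U_b\subset\{t>t_1\}$, we may take $u=a$ for $t<t_1$.
\end{lemma}

\begin{proof}
Take $a_i\in(a,b)$ with $a_i\downarrow a$. Let $\beta_i\in C^1(\R)$ equal $s^q$ on $[a_i,b]$ and be affine outside. We solve
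\[
\partial_t\beta_i(u_i)-\dv\cA(x,t,\nabla u_i)=i\chi_{U_a}(a_i-u_i)+i\chi_{U_b}(b-u_i)
\]
with $u_i=a_i$ on the parabolic boundary of $Q$. For $w=\beta_i(u_i)-\beta_i(a_i)$ the problem has the form $w'+Aw=0$ with zero initial value, where $A$ is bounded and coercive from $L^p(I;H^{1,p}_0(B))$ to its dual. The principal part is monotone in $\nabla w$ and continuous in $w$. By the Aubin--Lions lemma, $A$ is therefore pseudomonotone along sequences with bounded time derivatives. Such problems have a solution \cite[Chapter 3, \S1]{Lio}.

Testing with truncations of $w$ gives $a_i\le u_i\le b$, and $u_i=a_i$ for $t<t_1$ in the last case of the statement. So $u_i$ is a supersolution off $\overline U_a$ and a subsolution off $\overline U_b$. By \eqref{energy} the gradients are locally bounded in $L^p$, and then the right side of the equation is locally bounded in $L^1$. Thus $u_i\to a$ in $L^1_{\rm loc}(U_a)$ and $u_i\to b$ in $L^1_{\rm loc}(U_b)$. By \eqref{energy} again, $\nabla u_i\to0$ in $L^p_{\rm loc}(U_a\cup U_b)$. Now apply Lemma~\ref{stab}.
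\end{proof}

We turn to lower bounds. The first is a De Giorgi lemma.

\begin{lemma}\label{DG}
There are $T_*,\alpha_0\in(0,1)$ with the following properties. Let $0\le v\in\cS_m$ near $\overline B_1\times[0,T]$, where $T\le T_*$.
\begin{enumerate}
\item[(i)] If $v(\cdot,0)\ge1$ in $B_1$, then $v\ge\frac12$ in $B_{1/2}\times(0,T)$.
\item[(ii)] If $T=T_*$ and $\mu(B_1\cap\{v(\cdot,0)<1\})\le\alpha_0\mu(B_1)$, then $v\ge\frac14$ in $B_{1/2}\times(T_*/2,T_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\mu(B_1)=1$. For $\frac14\le k\le1$ we have $c(k-v)_+^2\le G_k(v)\le C\chi_{\{v<k\}}$. Let $k'<k$, let $0\le\zeta\le1$ be a cutoff function, and put
\[
Z=\int_{\{v(\cdot,0)<k\}}\zeta^p(\cdot,0)\,d\mu+\int_{\{v<k\}}(|\nabla\zeta|^p+|\partial_t\zeta|)\,d\nu .
\]
By \eqref{energy}, the time slices of $\{v<k',\ \zeta=1\}$ have measure at most $C(k-k')^{-2}Z$. H\"older's inequality on each slice and \eqref{sob} for $(k-v)_+\zeta$ then give
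\[
\nu(\{v<k',\ \zeta=1\})\le C(k-k')^{-p-2\gamma}Z^{1+\gamma}.
\]
Use this with time-independent cutoffs, with levels decreasing geometrically from $1$ to $\frac12$ and radii from $1$ to $\frac34$. If $\alpha=\mu(B_1\cap\{v(\cdot,0)<1\})$, the measures $Y_i$ of the sublevel sets satisfy
\[
Y_0\le T_*,\qquad Y_{i+1}\le C^{i+1}(Y_i+\alpha)^{1+\gamma}.
\]
Fix $T_*$ so small that the solution of the corresponding equalities with $\alpha=0$ tends to zero \cite[Chapter I, Lemma 4.1]{DiB}. This proves (i).

Each term of that solution is continuous in $\alpha$. Hence the measure of $\{v<\frac12\}\cap(B_{3/4}\times(0,T_*))$ tends to zero with $\alpha$, uniformly in $v$. Iterate a second time, with levels from $\frac12$ to $\frac14$, radii from $\frac34$ to $\frac12$, and cutoffs that vanish at initial times increasing from $0$ to $T_*/2$. Now $Y_{i+1}\le C^{i+1}Y_i^{1+\gamma}$, and (ii) follows if $\alpha_0$ is small.
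\end{proof}

The next lemma is the expansion of positivity of \cite{DGV}. Since $\beta$ need not be homogeneous, we derive it from a logarithmic estimate.

\begin{lemma}\label{expand}
There are $\theta\in(0,\frac12)$ and $L>1$ with the following property. If $0\le v\in\cS_m$ near $\overline B_8\times[0,L]$ and $v(\cdot,0)\ge1$ on at least half of $B_1$, then $v(\cdot,t)\ge\theta$ in $B_2$ for some $t\in(0,L)$.
\end{lemma}

\begin{proof}
Normalize $\mu(B_8)=1$, and put
\[
\zeta=\min\{1,(2-|x|/4)_+\},\qquad y(k,t)=\int_{\{v(\cdot,t)\ge k\}}\zeta^p\,d\mu .
\]
By doubling, $y(1,0)\ge y_0$ for a constant $y_0\in(0,1)$. This is all we use of the hypothesis.

For $0<h\le1$ take $f(s)=((s+h)^{1-p}-(1+h)^{1-p})_+$ in Lemma~\ref{chain}. Then $F$ equals a constant $P_h\le Ch^{1-p}$ on $[1,\infty)$, with $P_1\ge c$, and $F(k)\le Ck^mh^{1-p}$. Let $\psi_h=\log_+\frac{1+h}{v+h}$. Testing with $\zeta^p$ and using Young's inequality, we get for $0<k\le1$
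\begin{equation}\label{log}
P_h\,y(k,t)+Ck^mh^{1-p}\ge P_h\,y(1,0)+c\int_0^t\!\!\int|\nabla\psi_h|^p\zeta^p\,d\nu-Ct .
\end{equation}
The choice $h=1$ gives constants $k_1,t_1\in(0,1)$ such that $y(k_1,t)\ge y_0/2$ for $t<t_1$. For these times, $\{v\ge k_1\}$ has measure at least $y_0/4$ in the ball $\{\zeta^p>y_0/4\}\supset B_4$.

Suppose that
\begin{equation}\label{low}
\mu(B_4\cap\{v(\cdot,t)<h\})>\alpha_0\mu(B_4)\qquad\text{for a.e. }t\in(0,t_1),
\end{equation}
where $h<k_1/2$. The Poincar\'e inequality on that ball gives $\int|\nabla\psi_h|^p\zeta^p\,d\mu\ge c\log^p(k_1/2h)$. Fix $h$ so small that the last two terms of \eqref{log} add up to at least $2$ for $t\in(t_1/2,t_1)$. Then fix $k$ with $Ck^mh^{1-p}\le1$. We obtain
\[
y(k,t)\ge y(1,0)+ch^{p-1}\qquad\text{for }t\in(t_1/2,t_1).
\]
Rescale by \eqref{scale} with this $k$ and $r=1$, and start again from such a time, with the same constants. Since $y\le1$, condition \eqref{low} fails after a bounded number of repetitions. Lemma~\ref{DG}(ii), applied in $B_4$ at the level $h$, then gives the claim.
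\end{proof}

The last two lemmas are upper bounds. The first says that little mass is needed to keep a supersolution at a small height on a set.

\begin{lemma}\label{mass}
Let $mp'>1$. Let $v\in\cS_m$ in a cylinder $Q$, with $0\le v\le\ell\le1$, and assume $\inf v>0$ if $m<1$. Then, for every compact $K\subset Q$,
\[
\sigma(K)\le C\ell^{\,mp'-1}\capa(K,Q).
\]
\end{lemma}

\begin{proof}
Let $(\vp,\bF,\lambda)$ be admissible for $K$, and let $\cE$ be the corresponding value of the functional defining the capacity. Put
\[
\alpha=1-p(1-m)\in(0,1],\qquad f(s)=\big(1-(s/\ell)^\alpha\big)_+,\qquad w=\beta(v),
\]
and $X=\ell^{-\alpha}\int|\nabla w|^p\vp^p\,d\nu<\infty$. Since $\alpha-1=p(m-1)$, \eqref{sf} gives $\langle\sigma_f,\vp^p\rangle\ge cX$. Also $\sigma(K)\le\langle\sigma,\vp^p\rangle$, because $\vp^p$ dominates a smooth nonnegative function equal to $1$ on $K$.

Let $\psi$ be either $w$ or $F(v)$. Then $0\le\psi\le C\ell^m$ and $|\nabla\psi|\le|\nabla w|$. Applying the decomposition of $\partial_t\vp$ to $\psi\vp^{p-1}$, by approximation, we find
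\begin{align*}
\Big|\int\psi\,\partial_t\vp^p\,d\nu\Big|&\le C\int|\bF|\big(\vp|\nabla w|+\ell^m|\nabla\vp|\big)\,d\nu+C\ell^m|\lambda|(Q)\\
&\le C(\ell^\alpha X)^{1/p}\cE^{1/p'}+C\ell^m\cE .
\end{align*}
Since $|\nabla v|\le C\ell^{1-m}|\nabla w|$, we also have $\int|\bA||\nabla\vp^p|\,d\nu\le C(\ell X)^{1/p'}\cE^{1/p}$. By Young's inequality,
\[
\sigma(K)+cX\le\langle\sigma+\sigma_f,\vp^p\rangle\le cX+C\big(\ell^{\alpha/(p-1)}+\ell^m+\ell^{p-1}\big)\cE .
\]
The smallest of the three exponents is $\alpha/(p-1)=mp'-1$.
\end{proof}

The second is a version, with a measure on the right side, of the estimates for growing initial data in \cite{BCP,DH}.

\begin{lemma}\label{growth}
There are $\kappa\in(0,1)$ and $C_*\ge1$ with the following property. Let $\rho,R>0$ and $0<t_2-t_1\le\tau$, and put $D(r)=(r^p/\tau)^{1/(p-1-m)}$. Let $v\le\kappa D(R)$ be a bounded function on $\R^{n+1}$ that belongs to $\cS_m$ near $\overline B_{2R}\times[t_1,t_2]$. Suppose that, for $\rho\le r\le2R$,
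\[
\avint_{B_r}v_+^m(\cdot,t_1)\,d\mu\le(\kappa D(r))^m,\qquad\frac{\sigma(B_r\times(t_1,t_2))}{\mu(B_r)}\le(\kappa D(r))^m .
\]
Then
\begin{gather}
\avint_{B_r}v_+^m(\cdot,t)\,d\mu\le C_*(\kappa D(r))^m\qquad\text{for }r\ge\rho,\ \ t_1<t<t_2,\label{g1}\\
\int_{t_1}^{t_2}\avint_{B_\rho}v_+^{p-1}\,d\mu\,dt\le\tau D(\rho)^{p-1}.\label{g2}
\end{gather}
\end{lemma}

\begin{proof}
Both claims are trivial for radii larger than $R$, so let $\rho\le R$. For $r\in[\rho,R]$ we use \eqref{scale} with $k=\kappa D(r)$. The new time variable is the same for all $r$, and it runs over an interval $(0,T)$ with $T\le\kappa^{p-1-m}$. Put
\[
\alpha=\frac{m\gamma}{2p},\qquad s=(1+\alpha)(p-1),\qquad s'=p-1-\alpha+m\gamma>s,
\]
and, in the new time variable,
\[
W_r=1+\frac{v_+}{\kappa D(r)},\qquad J(t)=\sup_{\rho\le r\le R}\int_0^t\avint_{B_r}W_r^s\,d\mu\,dt' .
\]
Since $W_r\le W_\rho$ is bounded, $J$ is continuous and $J(0)=0$. We have $W_r\le CW_{2r}$, and $W_{2r}\le2$ if $2r>R$. So the integral of $W_r^s$ with $B_{2r}$ in place of $B_r$ is at most $C(1+J(t))$.

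Fix $r$ and rescale, so that $W_r$ becomes $W=1+v_+$ and $\mu(B_1)=1$. Subtract \eqref{sf}, with $f(\xi)=(1+\xi_+)^{-\alpha}$, from the identity defining $\sigma$. This gives
\[
\partial_t\Phi-\dv\big((1-W^{-\alpha})\bA\big)+\alpha\cA_0W^{-1-\alpha}|\nabla W|^p\,\nu\le\sigma,
\]
where $\Phi=\beta(v)-F(v)$ satisfies $cW^m-C\le\Phi\le Cv_+^m$. Test with $\zeta(x)^p$, where $\zeta$ is a cutoff function between $B_1$ and $B_2$. By Young's inequality and the hypotheses,
\begin{equation}\label{g3}
\esssup_{(0,t)}\int_{B_1}W^m\,d\mu+\int_0^t\!\!\int\big|\nabla\big(\zeta W^{\frac{p-1-\alpha}p}\big)\big|^p\,d\nu\le C(1+J(t)).
\end{equation}
H\"older's inequality and \eqref{sob} now give $\int_0^t\int_{B_1}W^{s'}d\nu\le C(1+J(t))^{1+\gamma}$. Using H\"older's inequality once more and taking the supremum over $r$, we get
\[
J(t)\le CT^{1-s/s'}(1+J(t))^2 .
\]
If $\kappa$ is small, this excludes $J(t)=1$. Hence $J<1$ on $(0,T)$. Now \eqref{g1} follows from \eqref{g3}, and \eqref{g2} follows from $J\le1$.
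\end{proof}

\section{Boundary analysis}\label{S4}

From now on $z_0=(0,0)\in\partial\Omega$. Inequalities between functions are meant almost everywhere.

\subsection{Reduction of the oscillation when the complement is thick}

We first show that a single set $E_j(r)$ of large capacity raises a supersolution in a full neighbourhood of the origin.

\begin{lemma}\label{gain}
There is $c_0>0$, and for each $\ell>0$ there is $\Lambda(\ell)$, with the following property. Write $d=d_{m,j}(r)$. Let $0\le v\in\cS_m$ in $B_{20r}\times(-4\tau_j,4\tau_j)$, with $v\ge\ell$ near $E_j(r)$. If $\cC_j(r)>\Lambda(\ell)d^m$, then
\[
v\ge c_0d\qquad\text{in }B_{r/2}\times(-\tau_j/4,\tau_j/4).
\]
\end{lemma}

\begin{proof}
Rescale by \eqref{scale} with $k=d$. Then $r$, $\tau_j$ and $\mu(B_1)$ become $1$, and $v\ge M:=\ell/d$ near the rescaled set $E$. Let $\theta$ be as in Lemma~\ref{expand} and put $k_i=k_0\theta^{-i}$, with $k_0\ge\theta^{-2}$ to be fixed. We distinguish two alternatives.

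\medskip\noindent\textbf{The first alternative.} \emph{For some $i\ge0$, $y\in B_3$ and $t\in(-4,-\frac12)$, we have $v(\cdot,t)\ge k_i$ on at least half of $B(y,2^{-i})$.}

Apply Lemma~\ref{expand} $i+2$ times, doubling the radius each time. This gives $v\ge k_0\theta^2\ge1$ on $B(y,4)\supset B_1$, after a total time of at most $CL(k_0\theta^2)^{m+1-p}$. Fix $k_0$ so that this time is less than $\frac14$. Lemma~\ref{DG}(i), at a level $2c_0\le1$ with $T_*(2c_0)^{m+1-p}\ge5$, gives the conclusion.

\medskip\noindent\textbf{The second alternative.} \emph{There are no such $i$, $y$ and $t$.}

We show that the capacity is then small. Fix $t_*\in(-4,-3)$, and for $2\le\rho\le3$ put
\[
Q_\rho=B_\rho\times\big(t_*,\tfrac{\rho-5}4\big),\qquad I(\rho)=\int_{Q_\rho}(1+v+|\nabla v|^{p-1})\,d\nu .
\]
Let $2\le\rho<\rho+h\le3$ and $X=I(\rho+h)/h$. Let $f$ be as in Lemma~\ref{chain}, with $f\le1$, so that $0\le F(v)\le C(1+v)$. Test $\sigma_f$, from the time $t_*$ on, with a cutoff function that equals $1$ on $Q_{\rho+h/2}$ and vanishes near the top and the side of $Q_{\rho+h}$. The term at $t_*$ is nonpositive, so $\sigma_f(Q_{\rho+h/2})\le CX$. Together with \eqref{sf} for $f(s)=(1-s/k)_+$, this gives
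\begin{equation}\label{flux}
\sigma_f(Q_{\rho+h/2})\le CX,\qquad\int_{Q_{\rho+h/2}\cap\{v<k\}}|\nabla v|^p\,d\nu\le CkX\quad\text{for all }k>0 .
\end{equation}

Let $2^{-i}\le h/2$. Cover $B_\rho$ by balls of radius $2^{-i}$, centred in $B_\rho$ and with bounded overlap. At each time, the function $(\min\{v,k_{i+1}\}-k_i)_+$ vanishes on half of each ball. Hence \eqref{sob} and \eqref{flux} give
\begin{equation}\label{tail}
\nu(Q_\rho\cap\{v\ge k_{i+1}\})\le C2^{-ip}k_i^{1-p}X .
\end{equation}
By \eqref{flux}, \eqref{tail} and H\"older's inequality, the set $\{k_{i+1}\le v<k_{i+2}\}$ contributes at most $C2^{-i}X$ to $I(\rho)$. Summing these contributions from $i$ on, we get
\[
I(\rho)\le Ck_i+C(k_iX)^{1/p'}+C2^{-i}X .
\]
Take the least $i$ with $2^{-i}\le\eps h$, where $\eps$ is a small constant. Then $k_i$ is bounded by a multiple of a power of $1/h$, and Young's inequality yields $I(\rho)\le\frac12I(\rho+h)+Ch^{-C}$. The standard iteration lemma \cite[Lemma 6.1]{Giu} gives $I(5/2)\le C$. Returning to \eqref{flux} and \eqref{tail}, we conclude that, for all $k>0$,
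\begin{equation}\label{three}
\sigma_f(Q_2)+\frac1k\int_{Q_2\cap\{v<k\}}|\nabla v|^p\,d\nu+k^{p-1}\nu(Q_2\cap\{v>k\})\le C .
\end{equation}

We now build a competitor for the capacity. Let $f_1(s)=\min\{1,(2-2s/M)_+\}$ and $f_2(s)=f_1(2s)$. The function $\phi=f_1-f_2\ge0$ is supported in $[M/4,M]$. Put $\Phi(s)=\int_0^s\phi\,d\beta$, so that $\Phi(M)$ is comparable to $M^m$. Let $\zeta\in C_0^\infty(B_2\times(-3,-\frac34))$ be a cutoff function equal to $1$ near $\overline B_1\times[-2,-1]$, and set
\[
\vp=\frac{\zeta\,\Phi(v)}{\Phi(M)},\qquad\bF=\frac{\zeta\,\phi(v)\bA}{\Phi(M)} .
\]
Then $0\le\vp\le1$, $\vp=1$ near $E$, and $\lambda=\partial_t\vp-\dv\bF$ satisfies
\[
\Phi(M)\lambda=\zeta(\sigma_{f_1}-\sigma_{f_2})+\big(\Phi(v)\partial_t\zeta-\phi(v)\bA\cdot\nabla\zeta\big)\nu .
\]
By \eqref{three} and the bound on $I(2)$,
\[
\int|\nabla\vp|^p\,d\nu\le CM^{1-p},\qquad\int|\bF|^{p'}d\nu\le CM^{1-mp'},\qquad|\lambda|(Q_2)\le CM^{-m}.
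\]
Mollification in time makes $\vp$ a test function and preserves these properties. In the original variables, the three quantities are multiplied by $\mu(B_r)$ and, respectively, by $d^{m+1-p}$, $d^{1-m/(p-1)}$ and $1$. Since $M=\ell/d$,
\[
\cC_j(r)\le C\big(\ell^{1-p}+\ell^{1-mp'}+\ell^{-m}\big)d^m=:\Lambda(\ell)d^m .
\]
This contradicts the hypothesis, so the first alternative holds.
\end{proof}

\begin{corollary}\label{osc}
Assume \eqref{W}. Let $0<a_0\le b_0$ and $\eps>0$, and let $V_0$ be an open neighbourhood of $z_0$. There is a neighbourhood $V$ of $z_0$ with the following properties, for all $b\in[a_0,b_0]$ and all $u$ with values in $[a_0,b_0]$.
\begin{enumerate}
\item[(i)] If $u$ is a supersolution in $V_0$ and $u\ge b$ near $V_0\setminus\Omega$, then $u\ge b-\eps$ in $V$.
\item[(ii)] If $u$ is a subsolution in $V_0$ and $u\le b$ near $V_0\setminus\Omega$, then $u\le b+\eps$ in $V$.
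\end{enumerate}
If $q<1$ and \eqref{R} holds as well, then \textup{(i)} is also true for $a_0=0$.
\end{corollary}

\begin{proof}
Take $m=1$, $\Gamma=\Gamma(q,a_0,b_0)$ and $\Lambda=\Lambda(\eps)$. By \eqref{W}, there are radii $r_j$, for $j$ in an infinite set, such that the numbers $d_j=d_{1,j}(r_j)\le1$ satisfy $\cC_j(r_j)>\Lambda d_j$ and $\sum d_j=\infty$.

We extract a nested family of cylinders. Fix an integer $N$ with $2^{N/2}\ge40^p$, and keep only one residue class modulo $N$ on which the series diverges. Say that $j'>j$ \emph{dominates} $j$ if
\[
d_{j'}^{\,p-2}\ge2^{(j'-j)/2}d_j^{\,p-2}.
\]
This relation is transitive. Since $d_j\le1$, every index is either undominated or dominated by an undominated index. The terms dominated by $j'$ add up to at most $Cd_{j'}$. Hence the series over the undominated indices $j_1<j_2<\cdots$ diverges. If $j'>j$ and $r_{j'}>r_j/40$, then $j'$ dominates $j$. Therefore $r_{j_{k+1}}\le r_{j_k}/40$, and
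\[
Q^{k+1}\subset B_{r_{j_k}/2}\times(-\tau_{j_k}/4,\tau_{j_k}/4),\qquad\text{where }\ Q^k=B_{20r_{j_k}}\times(-4\tau_{j_k},4\tau_{j_k}).
\]
Dropping finitely many indices, we may assume $Q^1\subset V_0$.

If $u\ge a$ in $Q^k$ with $a_0\le a\le b-\eps$, then Lemma~\ref{gain} for $u-a$ gives $u\ge a+c_0d_{j_k}$ in $Q^{k+1}$. So (i) holds with $V=Q^k$ as soon as $c_0\sum_{i<k}d_{j_i}\ge b_0$. For (ii), use the functions $a-u$.

Finally, let $a_0=0$. We may assume $b\ge\eps$. By \eqref{R}, Lemma~\ref{gain} with $m=q$ and $\ell=\eps$ applies to $u$ in some cylinder inside $V_0$. It gives a positive lower bound in a neighbourhood of $z_0$, and neither the bound nor the neighbourhood depends on $u$. This reduces the claim to the case already proved.
\end{proof}

\subsection{The case when \eqref{W} or \eqref{R} fails}

\begin{lemma}\label{thin}
If \eqref{W} fails, there is a positive $g\in C(\partial\Omega)$ such that
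\[
\liminf_{\Omega\ni z\to z_0}\uH g(z)<g(z_0).
\]
If $1-1/p<q<1$ and \eqref{R} fails, there is a nonnegative $g$ with this property.
\end{lemma}

\begin{proof}
We treat the two cases together.

In \emph{Case I}, $\sum\delta_j(\Lambda)<\infty$ for some $\Lambda$. We take $m=1$ and $\Gamma=\Gamma(q,1,2)$.

In \emph{Case II}, $\cC_j(r)\le\Lambda d_{q,j}(r)^q$ for some $\Lambda$, all large $j$ and all $r\le\tau_j^{1/p}$. We take $m=q$.

In both cases $mp'>1$.

\medskip\noindent\emph{Step 1: times, radii and levels.}
Let $\kappa$ and $C_*$ be as in Lemma~\ref{growth}, and fix an integer $N\ge3$ with $2^{Nm/(p-1-m)}\ge C_*$. Below we choose $H\ge1$ depending only on the data, and $\ell\in(0,1)$ depending only on the data and $\Lambda$. Given these, we choose a large integer $j_0$. Put
\[
T_k=\tau_{j_0+kN},\qquad J_k=\{j:\ T_{k+1}\le\tau_j\le T_k\},\qquad D_k(r)=\Big(\frac{r^p}{2T_k}\Big)^{\frac1{p-1-m}} .
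\]
By the choice of $N$,
\begin{equation}\label{room}
C_*D_k(r)^m\le D_{k+1}(r)^m .
\end{equation}
Let $k_*\ge1$ be an arbitrary integer.

In Case I, let $e_k=\max_{j\in J_k}\delta_j(\Lambda)$, and define $\omega_k$, $\rho_k$ and $l_k$ by
\[
\omega_0=e_0+T_0,\qquad\omega_{k+1}=e_{k+1}+\frac{\omega_k}2,\qquad D_k(\rho_k)=\omega_k,\qquad l_k=H\sum_{i<k}\omega_i .
\]
Since $\sum\omega_k=2T_0+2\sum e_k$, we can choose $j_0$ so that $H\sum\omega_k\le\ell/4$.

In Case II, choose $j_0$ so that the assumed bound holds for $j\ge j_0$. Put $l_k=0$ and $\rho_k=\rho$ for all $k$, where $D_{k_*}(\rho)=\ell/4$.

In both cases $j_0$ is independent of $k_*$, and
\begin{gather}
l_{k_*}+D_{k_*}(\rho_{k_*})\le\ell/4,\label{small}\\
\cC_j(r)\le\Lambda d_{m,j}(r)^m\qquad\text{for }j\in J_k,\ \ \rho_k\le r\le\tau_j^{1/p}.\label{inactive}
\end{gather}
In Case I, \eqref{inactive} holds because $d_{1,j}(r)>D_k(\rho_k)\ge\delta_j(\Lambda)$.

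\medskip\noindent\emph{Step 2: the boundary datum and a supersolution above it.}
Let
\[
K=\big(\overline B_1\times[-T_0/2,1]\big)\setminus\Omega .
\]
Let $0\le\psi\le1$ be continuous and supported in $B_1\times(-T_0/2,1)$, with $\psi(z_0)=1$. Set
\[
\begin{array}{llll}
g=1+\ell\psi,\quad&a=1,&b=1+\ell\quad&\text{in Case I},\\[2pt]
g=\ell\psi,&a=\kappa D_0(\rho),\quad&b=\ell&\text{in Case II}.
\end{array}
\]
The function $g$ does not depend on $k_*$. Let $Q$ be a cylinder containing $\overline\Omega$ and $\overline B_2\times[-3,3]$, and let $U\subset\{t>-T_0\}$ be a small neighbourhood of $K$ with $\nu(\partial U)=0$. Lemma~\ref{cond}, with $U_a=\emptyset$ and $U_b=U$, gives a supersolution $u$ in $Q$ that belongs to the upper class of $g$. Its measure $\sigma$ is carried by $\overline U$.

Put $v=u-1$ in Case I and $v=u$ in Case II, and extend $v$ by zero outside $Q$. Then $0\le v\le\ell$. Define $R_k$ by $\kappa D_k(R_k)=\ell$. If $\ell$ is small, then $(4R_k)^p\le T_{k+1}$ for all $k$. We claim that $\ell$ and $U$ can be chosen so that
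\begin{equation}\label{meas}
\sigma\big(B_r\times[-2T_k,-T_{k+1}]\big)\le(\kappa D_k(r))^m\mu(B_r)\qquad\text{for }k<k_*,\ \ \rho_k\le r\le2R_k .
\end{equation}
There are finitely many triples $(k,j,r')$ with $k<k_*$, $j\in J_k$ and $r'\in[\rho_k,4R_k]$ a power of $2$. By \eqref{inactive} and the continuity of the capacity, we can take $U$ so small that, for all of them, the set $\overline U\cap(\overline B_{r'}\times[-2\tau_j,-\tau_j])$ has capacity at most $2\Lambda d_{m,j}(r')^m\mu(B_{r'})$ in $B_{2r'}\times(-3\tau_j,0)$. Given $r$, take $r'\in[r,2r)$, apply Lemma~\ref{mass} and sum over $j\in J_k$. The left side of \eqref{meas} is then at most
\[
C\ell^{\,mp'-1}\Lambda D_k(r)^m\mu(B_r),
\]
with $C$ depending only on the data. A small $\ell$ gives \eqref{meas}.

\medskip\noindent\emph{Step 3: the iteration.}
We claim that for $0\le k\le k_*$ there is $s_k\in(-2T_k,-T_k)$ such that
\begin{equation}\label{ind}
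\avint_{B_r}(v(\cdot,s_k)-l_k)_+^m\,d\mu\le(\kappa D_k(r))^m\qquad\text{for all }r\ge\rho_k .
\end{equation}
For $k=0$ this holds because $u=a$ for $t<-T_0$.

Assume \eqref{ind} for some $k<k_*$. By \eqref{meas}, Lemma~\ref{growth} applies to $v-l_k$ on the interval $(s_k,-T_{k+1})$, with $\tau=2T_k$, $\rho=\rho_k$ and $R=R_k$. By \eqref{g2} we can choose $s_{k+1}\in(-2T_{k+1},-T_{k+1})$ such that
\begin{equation}\label{slice}
\avint_{B_{\rho_k}}(v(\cdot,s_{k+1})-l_k)_+^{p-1}\,d\mu\le2^{N+1}D_k(\rho_k)^{p-1}.
\end{equation}
For $r\ge\rho_k$, the inequality in \eqref{ind} at step $k+1$ follows from \eqref{g1}, \eqref{room} and $l_{k+1}\ge l_k$. This completes the induction in Case II.

In Case I it remains to consider $\rho_{k+1}\le r<\rho_k$. Since $\omega_{k+1}\ge\omega_k/2$, we have $\rho_{k+1}^p\ge2^{2-p-N}\rho_k^p$, and so $\mu(B_{\rho_k})\le C\mu(B_r)$. Moreover,
\[
(v-l_{k+1})_+\le(H\omega_k)^{2-p}(v-l_k)_+^{p-1}.
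\]
Hence \eqref{slice} gives
\[
\avint_{B_r}(v(\cdot,s_{k+1})-l_{k+1})_+\,d\mu\le CH^{2-p}\omega_k\le\frac{\kappa\omega_k}2\le\kappa D_{k+1}(r),
\]
once $H$ is large in terms of the data. This proves \eqref{ind}.

\medskip\noindent\emph{Step 4: conclusion.}
By \eqref{ind} and \eqref{small}, $v(\cdot,s_{k_*})\le\ell/4$ on a subset of $B_{\rho_{k_*}}$ of positive measure. Since $s_{k_*}$ is a Lebesgue point, $v<\ell/2$ on a subset of positive $\nu$-measure of
\[
B_{\rho_{k_*}}\times(-2T_{k_*},-T_{k_*}).
\]
We have $\rho_{k_*}^p\le2T_{k_*}$, so this cylinder lies in $B_1\times(-T_0/2,0)$ and shrinks to $z_0$ as $k_*\to\infty$. Since $v=\ell$ near $K$, almost all of that subset lies in $\Omega$. Finally, $\uH g\le u_*\le u$ almost everywhere in $\Omega$. Thus there are points of $\Omega$ arbitrarily close to $z_0$ at which $\uH g\le g(z_0)-\ell/2$.
\end{proof}

\subsection{Proving Theorems \ref{T1} and \ref{T2}}

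The necessity statements follow from Lemma~\ref{thin}. For sufficiency, assume either that \eqref{W} holds and $g>0$, or that $q<1$, \eqref{W} and \eqref{R} hold and $g\ge0$. Let $\eps>0$. Choose balls $V_0\Subset V_1$ in $\R^{n+1}$, centred at $z_0$, such that $\nu(\partial V_1)=0$ and $|g-g(z_0)|<\eps$ on $\partial\Omega\cap\overline V_1$.

We first show that both Perron solutions are at least $g(z_0)-2\eps$ near $z_0$. Put $a=\min g$ and $b=g(z_0)-\eps$. Both Perron solutions are at least $a$, so we may assume $a<b$. Let $V$ be given by Corollary~\ref{osc} for the range $[a,b]$.

Let $u$ be in the upper class of $g$. Extend $\min\{u,b\}$ by $b$ outside $\Omega$. The extension equals $b$ near $V_0\setminus\Omega$, so it is a supersolution in $V_0$, with values in $[a,b]$. Corollary~\ref{osc}(i) gives $u\ge b-\eps$ in $V\cap\Omega$. Hence $\uH g\ge b-\eps$ there.

Next take a cylinder $Q\supset\overline\Omega\cup\overline V_1$, and put $K=\overline V_0\setminus\Omega$. Apply Lemma~\ref{cond} with $U_a=Q\setminus\overline V_1$ and with neighbourhoods $U_b$ shrinking to $K$. The resulting functions $u_i$ are supersolutions in $V_0$, so $u_i\ge b-\eps$ in $V$. By Lemma~\ref{stab} and a diagonal argument, a subsequence converges to a subsolution $u$ in $Q\setminus K\supset\Omega$. Since $u\le b$, and $u=a$ outside $\overline V_1$, this function belongs to the lower class of $g$. Hence $\lH g\ge b-\eps$ in $V\cap\Omega$.

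The upper bounds are obtained by exchanging subsolutions and supersolutions, with the range $[g(z_0)+\eps,\ \max g+2\eps]$. This range lies in $(0,\infty)$, so Corollary~\ref{osc}(ii) applies. It shows that both Perron solutions are at most $g(z_0)+2\eps$ near $z_0$. Since $\eps$ was arbitrary, \eqref{reg} follows.\qed

\subsection{Applying the criterion}

\begin{example}\label{ex1}
Let $\Omega=\{|x|<\varrho(-t),\ -1<t<0\}$, where $\varrho$ is positive, continuous and nondecreasing on $(0,1]$. For every $\mu$, $\cA$ and $q$ as above, the origin is regular if and only if
\[
\liminf_{\tau\to0}\frac{\varrho(\tau)^p}\tau=0 .
\]
This contains the Petrovski\u{\i} criterion of \cite{BBG} for power cusps and $p>2$.

Suppose that the lower limit is zero, and fix $\delta\in(0,1)$. For infinitely many $j$, the radius $r$ with $d_{1,j}(r)=\delta$ exceeds $2\varrho(2\tau_j)$. Then \eqref{sob} on each time slice gives $\cC_j(r)\ge c\tau_jr^{-p}=c\delta^{2-p}$. If $c\delta^{1-p}>\Lambda$, it follows that $\delta_j(\Lambda)\ge\delta$ infinitely often. So \eqref{W} holds. Letting $\delta\to0$ shows that \eqref{R} holds too.

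If the lower limit is positive, then for large $j$ the set $E_j(r)$ is empty unless $r^p\ge c\tau_j$. In that range $\cC_j(r)\le C$ and $d_{1,j}(r)\ge c$. So $\delta_j(\Lambda)=0$ for large $\Lambda$ and $j$.
\end{example}

\begin{example}
Let $\mu$ be the Lebesgue measure and $2<p<n$. Suppose that, near the origin, $\Omega$ is the exterior of the closed unit ball of $\R^{n+1}$ centred at $(0,-1)$. Then $|x|\le2\sqrt{\tau_j}$ on $E_j(r)$. With $d=d_{1,j}(r)$, a cutoff function gives
\[
\cC_j(r)\le Cd^{2-p}\big(\sqrt{\tau_j}/r\big)^{n-p},\qquad r=(d^{p-2}\tau_j)^{1/p}.
\]
Hence $\delta_j(1)\le C\tau_j^\alpha$ for some $\alpha>0$. The top point of an exterior ball is therefore irregular, although it is regular for the heat equation.
\end{example}

\begin{example}\label{ex3}
For a compact set $A\times\{t_1\}\subset Q$ we have
\[
\tfrac12\mu(A)\le\capa(A\times\{t_1\},Q)\le2\mu(A).
\]
For the lower bound, apply the decomposition of $\partial_t\vp$ to $\vp\chi_{\{t<t_1\}}$. For the upper bound, take $\bF=0$ and $\vp=\psi(x)\chi(t)$, with $\chi$ supported in a short interval.

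Now let $\mu$ be the Lebesgue measure and $0<\vartheta<1$. Define $r_j$ by $d_{1,j}(r_j)=1/j$. For large $j$, let $A_j$ be a closed ball in $\{r_j/2\le|x|\le r_j\}$ with $\mu(A_j)=j^{-\vartheta}\mu(B_{r_j})$. Let $\Omega$ be $B_1\times(-1,1)$ with the origin and the sets $A_j\times\{-\frac32\tau_j\}$ removed.

Then $\cC_j(r)$ vanishes for $r<r_j/2$, is at most $Cj^{-\vartheta}$ for all $r$, and is at least $\frac12j^{-\vartheta}$ for $r=r_j$. So $\delta_j(\Lambda)\ge1/j$ for large $j$, and \eqref{W} holds. On the other hand, \eqref{R} holds exactly when
\[
\vartheta<\frac{q(p-2)}{p-1-q}.
\]
The right side increases strictly with $q$ and equals $1$ at $q=1$. Thus, for data that may vanish, no two exponents $q\in(1-1/p,1]$ give the same notion of regular point.
\end{example}

\begin{thebibliography}{99}

\bibitem{AL} H.~W. Alt and S.~Luckhaus. Quasilinear elliptic-parabolic differential equations. {\em Math. Z.}, 183:311--341, 1983.

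\bibitem{AP} R.~Anttila and M.~Parviainen. Uniqueness and comparison principle for Trudinger's parabolic equation with H\"older continuous boundary values. arXiv:2610.37835, 2026.

\bibitem{AKP} B.~Avelin, T.~Kuusi, and M.~Parviainen. Variational parabolic capacity. {\em Discrete Contin. Dyn. Syst.}, 35:5665--5688, 2015.

\bibitem{BCP} Ph. B\'enilan, M.~G. Crandall, and M.~Pierre. Solutions of the porous medium equation in $\R^N$ under optimal conditions on initial values. {\em Indiana Univ. Math. J.}, 33:51--87, 1984.

\bibitem{BBG} A.~Bj\"orn, J.~Bj\"orn, and U.~Gianazza. The Petrovski\u{\i} criterion and barriers for degenerate and singular $p$-parabolic equations. {\em Math. Ann.}, 368:885--904, 2017.

\bibitem{BBGP} A.~Bj\"orn, J.~Bj\"orn, U.~Gianazza, and M.~Parviainen. Boundary regularity for degenerate and singular parabolic equations. {\em Calc. Var. Partial Differential Equations}, 52:797--827, 2015.

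\bibitem{BBGS} A.~Bj\"orn, J.~Bj\"orn, U.~Gianazza, and J.~Siljander. Boundary regularity for the porous medium equation. {\em Arch. Ration. Mech. Anal.}, 230:493--538, 2018.

\bibitem{BDLS} V.~B\"ogelein, F.~Duzaar, N.~Liao, and L.~Sch\"atzler. On the H\"older regularity of signed solutions to a doubly nonlinear equation. Part II. arXiv:2108.02749, 2021.

\bibitem{DiB} E.~DiBenedetto. {\em Degenerate parabolic equations}. Springer, New York, 1993.

\bibitem{DGV} E.~DiBenedetto, U.~Gianazza, and V.~Vespri. Harnack estimates for quasi-linear degenerate parabolic differential equations. {\em Acta Math.}, 200:181--209, 2008.

\bibitem{DH} E.~DiBenedetto and M.~A. Herrero. On the Cauchy problem and initial traces for a degenerate parabolic equation. {\em Trans. Amer. Math. Soc.}, 314:187--224, 1989.

\bibitem{DPP} J.~Droniou, A.~Porretta, and A.~Prignet. Parabolic capacity and soft measures for nonlinear equations. {\em Potential Anal.}, 19:99--161, 2003.

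\bibitem{Ele} T.~Elenius. Characterization of intrinsic parabolic Harnack inequalities for doubly nonlinear equations of slow diffusion type. arXiv:2610.32496, 2026.

\bibitem{EG} L.~C. Evans and R.~F. Gariepy. Wiener's criterion for the heat equation. {\em Arch. Rational Mech. Anal.}, 78:293--314, 1982.

\bibitem{GZ} R.~Gariepy and W.~P. Ziemer. Thermal capacity and boundary regularity. {\em J. Differential Equations}, 45:374--388, 1982.

\bibitem{GL} U.~Gianazza and N.~Liao. A boundary estimate for degenerate parabolic diffusion equations. {\em Potential Anal.}, 53:977--995, 2020.

\bibitem{Giu} E.~Giusti. {\em Direct methods in the calculus of variations}. World Scientific, River Edge, 2003.

\bibitem{HK} P.~Haj\l asz and P.~Koskela. Sobolev met Poincar\'e. {\em Mem. Amer. Math. Soc.}, 145(688), 2000.

\bibitem{HKM} J.~Heinonen, T.~Kilpel\"ainen, and O.~Martio. {\em Nonlinear potential theory of degenerate elliptic equations}. Dover, Mineola, 2006.

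\bibitem{HL} E.~Henriques and R.~Laleoglu. Local H\"older continuity for some doubly nonlinear parabolic equations in measure spaces. arXiv preprint, August 2012.

\bibitem{KL} T.~Kilpel\"ainen and P.~Lindqvist. On the Dirichlet boundary value problem for a degenerate parabolic equation. {\em SIAM J. Math. Anal.}, 27:661--683, 1996.

\bibitem{KM} T.~Kilpel\"ainen and J.~Mal\'y. The Wiener test and potential estimates for quasilinear elliptic equations. {\em Acta Math.}, 172:137--161, 1994.

\bibitem{KKKP} J.~Kinnunen, R.~Korte, T.~Kuusi, and M.~Parviainen. Nonlinear parabolic capacity and polar sets of superparabolic functions. {\em Math. Ann.}, 355:1349--1381, 2013.

\bibitem{KiL} J.~Kinnunen and P.~Lindqvist. Pointwise behaviour of semicontinuous supersolutions to a quasilinear parabolic equation. {\em Ann. Mat. Pura Appl. (4)}, 185:411--435, 2006.

\bibitem{Kuu08} T.~Kuusi. Harnack estimates for weak supersolutions to nonlinear degenerate parabolic equations. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 7:673--716, 2008.

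\bibitem{Kuu09} T.~Kuusi. Lower semicontinuity of weak supersolutions to nonlinear parabolic equations. {\em Differential Integral Equations}, 22:1211--1222, 2009.

\bibitem{Lio} J.-L. Lions. {\em Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, Paris, 1969.

\bibitem{LSS} V.~Liskevich, I.~I. Skrypnik, and Z.~Sobol. Estimates of solutions for the parabolic $p$-Laplacian equation with measure via parabolic nonlinear potentials. {\em Commun. Pure Appl. Anal.}, 12:1731--1744, 2013.

\bibitem{LSW} W.~Littman, G.~Stampacchia, and H.~F. Weinberger. Regular points for elliptic equations with discontinuous coefficients. {\em Ann. Scuola Norm. Sup. Pisa (3)}, 17:43--77, 1963.

\bibitem{Maz} V.~G. Maz'ya. On the continuity at a boundary point of solutions of quasi-linear elliptic equations. {\em Vestnik Leningrad. Univ.}, 25(13):42--55, 1970.

\bibitem{Pet} I.~Petrowsky. Zur ersten Randwertaufgabe der W\"armeleitungsgleichung. {\em Compositio Math.}, 1:383--419, 1935.

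\bibitem{Skr} I.~I. Skrypnik. On the H\"older continuity of signed solutions to doubly nonlinear parabolic equations in the mixed degenerate/singular cases. arXiv:2602.14800, 2026.

\end{thebibliography}

\end{document}
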